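\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}[Theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\Or}{\mathrm O}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathcal O}

\begin{document}

\title{Intrinsic symmetry groups of links, mirror symmetries included}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57K10; Secondary 57M60}

\begin{abstract}
We characterise the subgroups of the Whitten group that are intrinsic symmetry groups of links in the $3$-sphere, for any number of components and with mirror symmetries included. This answers the realisation problem of Fox and Whitten. We also answer a question of Livingston by showing that no Brunnian link with four or more components has full symmetry group.
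\end{abstract}

\maketitle

\section{Introduction}

A \emph{symmetry} of an oriented link $L=L_1\cup\dots\cup L_n$ is a diffeomorphism $\varphi$ of $S^3$ that maps the set $L$ to itself. It determines a sign $\chi$, equal to $-1$ when $\varphi$ reverses the orientation of $S^3$, a permutation $\sigma$, and signs $\epsilon_i$ such that $\varphi(L_i)=\epsilon_iL_{\sigma(i)}$. These data form an element of the \emph{Whitten group}
\[
\Gamma_n=\{\pm1\}\times(\{\pm1\}^n\rtimes S_n).
\]
The elements that arise make up the \emph{intrinsic symmetry group} $\Sigma(L)$. For a knot, it records invertibility and positive and negative amphicheirality.

Fox and Whitten asked which subgroups of $\Gamma_n$ are of the form $\Sigma(L)$ (see \cite{W} and \cite[Problem 2]{L}). The following is known.
\begin{enumerate}
\item All five subgroups of $\Gamma_1$ occur. Of the $27$ conjugacy classes of subgroups of $\Gamma_2$, $21$ were found in the link tables \cite{CCMP}, and five are listed as open in \cite{L}.
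\item Livingston \cite{L} proved that $\Gamma_n$ is the group of a non-split link for every $n$. He also found the first obstruction: for $n\ge6$, the permutations induced by orientation-preserving symmetries never form the alternating group $A_n$.
\end{enumerate}

Our aim is to give a necessary and sufficient condition, valid for all $n$. If a finite group $G<\Or(4)$ preserves a link $\Lambda$, we write $G_\Lambda$ for its image in the Whitten group. A component of $\Lambda$ is \emph{axial} if it is the axis of a non-trivial rotation in $G$. We use two algebraic operations, defined in Section~\ref{s:construct}. \emph{Grafting} is a wreath product in which the signs of the factors are required to match, and it models the satellite construction. The \emph{split sum} models the split union.

\begin{Theorem}\label{thm:main}
{\rm(1)} A subgroup of $\Gamma_n$ is the intrinsic symmetry group of a non-split link if and only if it is obtained by successive graftings, starting from one of the groups
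\begin{itemize}
\item[(a)] $G_\Lambda$, where $G<\Or(4)$ is finite and $\Lambda$ is a $G$-invariant link with at least one non-axial component,
\item[(b)] $\Sigma(\Lambda)$, where $\Lambda$ consists of two or more disjoint great circles,
\end{itemize}
and inserting at each stage groups of the following kinds:
\begin{itemize}
\item[(c)] the group $S_k\times\{\pm1\}^2$ of $k$ parallel cores of a solid torus,
\item[(d)] the group induced by a finite subgroup of $\Or(2)\times\Or(2)$ on an invariant link in the standard solid torus.
\end{itemize}

{\rm(2)} A subgroup of $\Gamma_n$ is the intrinsic symmetry group of a link if and only if it is a split sum of groups as in {\rm(1)}.
\end{Theorem}

The answer is recursive, like Babai's description of the automorphism groups of planar graphs \cite{Ba}. It reduces the problem to the finite subgroups of $\Or(4)$, which are classified \cite{CS}, and their invariant links. We do not tabulate the resulting groups for particular $n$.

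Mirror symmetries impose restrictions that the orientation-preserving subgroup does not see.

\begin{Theorem}\label{thm:example}
Let $p$ be an odd prime, and let $(\Z/p)^2<\Gamma_{p^2}$ act regularly on the components, with all signs positive. This group is an intrinsic symmetry group. Its product with the element that only changes $\chi$ is not.
\end{Theorem}

There are Brunnian links with two and three components whose group is the full Whitten group, and Livingston asked whether there are any with more components \cite{L}.

\begin{Theorem}\label{thm:brunnian}
If $L$ is a Brunnian link with $n\ge4$ components, then $\Sigma(L)$ does not map onto $\{\pm1\}\times S_n$. In particular, $\Sigma(L)\ne\Gamma_n$.
\end{Theorem}

For the necessity in Theorem~\ref{thm:main} we follow Livingston in studying an invariant piece of the JSJ decomposition, re-embedded in $S^3$ as in Budney's work \cite{Bu}. The main difficulty is to realise the groups (a) and (d). Paoluzzi and Porti \cite{PP} construct hyperbolic links with a prescribed finite symmetry group, but here the components are prescribed as well. Moreover, when $G$ contains reflections, every component may be forced to lie in a mirror, where it cannot be made more complicated.

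We therefore add a $G$-invariant trivial link and replace its components by exteriors of knots of suitable symmetry types. This device was used by Paoluzzi and Sakuma \cite{PS} to extend orientation-reversing symmetries for an action of $(\Z/2)^2$. The new point is a way of choosing the trivial link for an arbitrary $G$, so that no unwanted symmetry survives. It rests on Serre's fixed point criterion for actions on trees.

In Section~\ref{s:construct} we define the two operations and realise them by links. Section~\ref{s:linear} realises the groups (a) and (d), and Section~\ref{s:structure} proves necessity. The three theorems are proved in Section~\ref{s:proofs}. Section~\ref{s:circles} contains the construction of the trivial link.

\section{Constructing the links}\label{s:construct}

\subsection{Tools}
A \emph{piece} of a non-split link is a piece of the JSJ decomposition of its exterior. We use the following results.

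\begin{itemize}
\item[(T1)] Every symmetry of a non-split link is isotopic to one that permutes the pieces and acts isometrically on the hyperbolic ones. A hyperbolic piece has finite isometry group.

\item[(T2)] Let $Q\subset S^3$ be a connected submanifold bounded by tori, with complementary regions $Y_i$. Replace each $Y_i$ by a solid torus whose meridian is the slope that is null-homologous in $Y_i$. The result is $S^3$, and the cores form a link $L^Q$ with exterior $Q$. The cores that replace regions other than solid tori form a trivial link \cite[\S2]{Bu}.

\item[(T3)] Suppose that $Q$ is Seifert fibred, and is neither a solid torus nor $T^2\times I$. Then its fibration is unique, and $L^Q$ is a key-chain link or a union of fibres of a Seifert fibration of $S^3$ \cite{BuM}, \cite[\S3]{Bu}. Call a component \emph{ordinary} if its meridian meets the fibre once. The ordinary components can be permuted arbitrarily by isotopies. There are at most two others, and their meridians meet the fibre different numbers of times.

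\item[(T4)] A smooth action of a finite group on $S^3$ is conjugate to an orthogonal one \cite{DL}.

\item[(T5)] If a finite group acts on a compact orientable $3$-manifold, then each compressible boundary component has a compressing disc that is equal to or disjoint from each of its translates \cite{MY}.

\item[(T6)] Let a group generated by $g_1,\dots,g_k$ act on a tree without inversions. If each $g_i$ and each $g_i^{-1}g_j$ fixes a vertex, then so does the group \cite[I.6.5]{Se}.
\end{itemize}

By (T4), a finite group of isometries of $Q$ that preserves the meridians of $L^Q$ may be regarded as a subgroup of $\Or(4)$ preserving $L^Q$.

For three knots with pairwise linking numbers zero, $\mu$ denotes Milnor's triple linking number. Up to a universal sign, it counts the triple points of Seifert surfaces each of which misses the other two knots \cite{MM}. It is $\pm1$ for the Borromean rings, and it changes sign when one knot is reversed.

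\subsection{The operations}
Let $\Gamma(X)$ be the Whitten group of a finite set $X$ of components. Subgroups are considered up to renumbering and reorienting the components. Put $\V=\{\pm1\}^2$, and for $\gamma\in\Gamma(X)$ and $x\in X$ put $s(\gamma,x)=(\chi,\epsilon_x)\in\V$.

In $S^3\subset\C^2$ let $W=\{|w|\le|z|\}$. This solid torus has \emph{core} $A=\{w=0\}$, and it is the exterior of the \emph{root} $R=\{z=0\}$. A \emph{pattern} is a non-empty link $J$ in the interior of $W$. A symmetry of $J\cup R$ that preserves $R$ carries the extra sign $\kappa=\chi\epsilon_R$, by which it acts on $H_1(W)$. These symmetries therefore induce a subgroup $\Theta(J)$ of $\Gamma(J)\times\{\pm1\}$. Any subgroup of a group $\Gamma(Z)\times\{\pm1\}$ is called a \emph{pattern group}, and for an element $\theta$ of it we put $s(\theta)=(\chi,\kappa)$.

The pattern groups in Theorem~\ref{thm:main} are the following.
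\begin{itemize}
\item[(c)] The group $\Pi_k$ of $k\ge1$ parallel copies of $A$. It consists of all elements with $\epsilon_1=\dots=\epsilon_k=\kappa$.
\item[(d)] The group induced by a finite subgroup of $\Or(2)\times\Or(2)$ on an invariant pattern.
\end{itemize}

The maps $(z,w)\mapsto(\bar z,w)$ and $(z,w)\mapsto(z,\bar w)$ generate a copy of $\V$, which gives two useful examples of kind (d). Acting on $A$, a subgroup $U<\V$ gives the group $\Pi_1^U$, defined by $\epsilon=\kappa$ and $(\chi,\epsilon)\in U$. Acting on a circle around the core in a meridian disc, $\V$ gives the group $\Psi$, defined by $\epsilon=\chi\kappa$.

\begin{definition}
Let $\Sigma<\Gamma(Y)$, and let $\Theta_a$ be pattern groups on sets $Z_a$. Choose an index $a(y)$ and an element $v_y\in\V$ for each $y\in Y$. Consider all $\gamma\in\Sigma$ whose permutation $\sigma$ satisfies $a(\sigma y)=a(y)$, together with elements $\theta_y\in\Theta_{a(y)}$ such that
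\begin{equation}\label{eq:match}
s(\theta_y)=v_y\,s(\gamma,y)\,v_{\sigma y}\qquad(y\in Y).
\end{equation}
Such a family acts on $X=\bigsqcup_y\{y\}\times Z_{a(y)}$ by $(y,z)\mapsto(\sigma y,\theta_yz)$, with component sign $\epsilon_z(\theta_y)$ and ambient sign $\chi(\gamma)$. The resulting subgroup of $\Gamma(X)$ is a \emph{graft} of the $\Theta_a$ into $\Sigma$. If $\Sigma$ is a pattern group, the graft is defined in the same way and retains the sign $\kappa(\gamma)$.
\end{definition}

Grafting is associative, and grafting $\Pi_1$ at every component, with a single index and all $v_y=1$, changes nothing. Grafting $\Psi$ at a component multiplies its sign by $\chi$. Grafting a pattern group into $\Psi$ multiplies its sign $\kappa$ by $\chi$.

\begin{definition}
Let $\Sigma_a<\Gamma(Z_a)$, and choose indices $a(i)$ and signs $\eta_i$ for $1\le i\le k$. The \emph{split sum} is a subgroup of $\Gamma(\bigsqcup_i\{i\}\times Z_{a(i)})$. An element with ambient sign $\chi$ belongs to it if it permutes the $k$ blocks by some $\sigma$ with $a(\sigma i)=a(i)$, and maps block $i$ to block $\sigma i$ by an element of $\Sigma_{a(i)}$ with ambient sign $\eta_i\chi\eta_{\sigma i}$.
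\end{definition}

We say that a subgroup of $\Gamma(X)$ is \emph{realised} if it is $\Sigma(L)$ for a non-split link $L$ other than the unknot. A pattern group is \emph{realised} if it is $\Theta(J)$ with $J\cup R$ non-split. The groups (b) and (c) are realised by definition, since two disjoint great circles have linking number $\pm1$.

\subsection{Labels}
\begin{Lemma}\label{lem:knots}
Every subgroup of $\V=\Gamma_1$ is $\Sigma(C)$ for infinitely many hyperbolic knots $C$.
\end{Lemma}

\begin{proof}
Take the closure of $\sigma_1^{c_1}\sigma_2^{-c_2}\cdots\sigma_1^{c_9}\sigma_2^{-c_{10}}$, with all $c_i\ge3$ odd. It is a knot, and it is hyperbolic by \cite{Me}. The braid admits no flype. By the Birman--Menasco classification \cite{BM}, the oriented knot therefore determines the cyclic sequence $(c_i)$ up to even rotations. Odd rotations give the mirror image, reflections that preserve the parity of the indices give the reverse, and the other reflections give the reversed mirror image (cf.\ \cite{J}). It remains to choose sequences with suitable stabilisers in the dihedral group of order $20$: the trivial group, the group generated by the half-turn or by a reflection of either kind, and the whole group.
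\end{proof}

To \emph{label} a component $O_j$ of a trivial link by a knot $C$ is to replace its tubular neighbourhood by the exterior $E(C)$, with meridian and longitude exchanged. The ambient manifold remains $S^3$. A symmetry with signs $(\chi,\epsilon)$ at $O_j$ extends over $E(C)$ exactly when
\begin{equation}\label{eq:label}
(\chi,\chi\epsilon)\in\Sigma(C).
\end{equation}
A hyperbolic label is \emph{new} if its exterior is not homeomorphic to any other piece occurring in the construction. When the link being labelled is non-split, the copies of $E(C)$ are pieces, so every symmetry permutes them. New labels of each symmetry type exist by Lemma~\ref{lem:knots}.

\begin{Lemma}\label{lem:buffer}
Each of $\Pi_1$ and $\Psi$ is realised by a pattern whose pieces are the Borromean exterior and the exterior of a new label.
\end{Lemma}

\begin{proof}
Let $R\cup K\cup O$ be the Borromean rings, drawn as three ellipses in the coordinate planes. The three coordinate reflections induce all elements that fix each component and satisfy $\epsilon_R\epsilon_K\epsilon_O=1$. No other such element occurs, because $\mu\ne0$.

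Label $O$ by a non-invertible knot $C$. Since $R\cup O$ is trivial, $R$ remains unknotted. If $C$ is positive-amphicheiral, then \eqref{eq:label} says that $\epsilon_O=\chi$, so that $\epsilon_K=\kappa$. If $C$ is negative-amphicheiral, it says that $\epsilon_O=1$, so that $\epsilon_K=\chi\kappa$.
\end{proof}

We call the pattern realising $\Pi_1$ a \emph{buffer}.

\begin{Lemma}\label{lem:graft}
A graft of realised pattern groups into a realised group, or into a realised pattern group, is realised.
\end{Lemma}

\begin{proof}
Let $L$ realise $\Sigma$, and let $J_a$ realise $\Theta_a$. For each $a$, insert $J_a$ into a buffer, and insert the result into a second buffer, using new labels throughout. Replace each component $L_y$ by the pattern so obtained for $a(y)$. To do this, use a diffeomorphism from $W$ to a tubular neighbourhood of $L_y$ that preserves longitudes and has signs $v_y$.

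All gluing tori are incompressible. Hence the new link is non-split, and the Borromean exteriors are among its pieces. A symmetry permutes these pieces, respecting their labels, and the two labels distinguish the outside of each pair of buffers from the inside. So it induces a symmetry $\gamma$ of $L$ preserving $a$, and symmetries $\theta_y$ of the patterns. Buffers transmit every pair of signs unchanged. Thus $\gamma$ and the $\theta_y$ fit together exactly when \eqref{eq:match} holds. If $L$ is a pattern, its root is left untouched.
\end{proof}

\section{Links with linear symmetry}\label{s:linear}

Let $G<\Or(4)$ be finite and let $\Lambda$ be a $G$-invariant link. A \emph{mirror} is the fixed sphere of a reflection in $G$. A non-axial component is either \emph{regular}, meaning that $1$ is the only element of $G$ fixing it pointwise, or \emph{planar}, meaning that it lies in a mirror. A component that meets the fixed set of $g\in G$ is $g$-invariant. It therefore lies in this fixed set or meets it in two points.

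We work in two settings at once.
\begin{itemize}
\item[(U)] $\Lambda$ has a non-axial component. In this setting we put $R=\emptyset$.
\item[(P)] $G<\Or(2)\times\Or(2)$, and $\Lambda$ is a pattern with root $R$. It has a regular component, or a planar component whose mirror contains the core $A$.
\end{itemize}

\begin{Proposition}\label{prop:linear}
In both settings, the group induced by $G$ on $\Lambda$ is realised.
\end{Proposition}

A \emph{station} on a non-axial component $K$ is a small ball about a generic point of $K$, containing two circles $M$ and $M'$. We require that $K\cup M\cup M'$ be the connected sum of $K$ and the Borromean rings. If $K$ is planar, we use the model with three ellipses, so that the reflection fixing $K$ preserves $M$ and $M'$ and reverses both. Stations are always inserted together with their $G$-translates.

The following lemma is proved in Section~\ref{s:circles}.

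\begin{Lemma}\label{lem:cut}
There are $G$-invariant links $\OO^0\subset\OO$, disjoint from $\Lambda\cup R$, with the following properties, where $B=\Lambda\cup R\cup\OO^0$ and $L'=\Lambda\cup R\cup\OO$.
\begin{enumerate}
\item $\OO^0$ contains the circles of a station, and $B$ has at least four components.
\item $R\cup\OO$ is a trivial link, and $L'$ is non-split.
\item Every torus in $S^3\setminus L'$ has a side $Y$ containing at most one component of $B$. If $Y$ contains one, that component generates $H_1(Y)$.
\end{enumerate}
\end{Lemma}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Choose a component $O_j$ in each $G$-orbit of $\OO$. Give it a new label $C_j$ such that the signs allowed by \eqref{eq:label} are exactly those of the stabiliser of $O_j$ in $G$. Transport this label over the orbit by $G$. The link $\Lambda\cup R$ becomes a non-split link, and $R$ remains unknotted by (2).

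The symmetries of the new link that preserve $R$ correspond to those symmetries $\varphi$ of $L'$ which
\begin{itemize}
\item preserve $\Lambda$, $R$ and each orbit in $\OO$, and
\item have, at each component of $\OO$, the same image and the same signs as some element of $G$.
\end{itemize}
All elements of $G$ are of this kind. We must show that any such $\varphi$ acts on $\Lambda\cup R$ as an element of $G$.

Let $K,M,M'$ be as in a station. After composing $\varphi$ with an element of $G$, we may assume that it preserves the orientation of $S^3$ and the oriented circle $M$. We shall show that it then acts trivially on the oriented components of $B$.

Among the links formed by $M$, a component of $\Lambda$ and a translate of $M'$, the only one in which $M$ is not split off is $K\cup M\cup M'$. So $\varphi$ preserves $K$ and $M'$. The stabiliser of $M'$ in $G$ is trivial or generated by a reflection, so $\varphi$ preserves the orientation of $M'$. Since $\mu\ne0$, it preserves that of $K$ too.

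Direct each JSJ torus of $L'$ towards the side containing all but at most one component of $B$. There is a unique piece $Q$ towards which all tori point, and $\varphi$ preserves it. Each complementary region of $Q$ contains at most one component of $B$. If $Q$ were Seifert fibred, a vertical torus would separate two components of $B$ from the others, contrary to (3). Hence $Q$ is hyperbolic, and $\varphi$ induces an orientation-preserving symmetry $\psi$ of $L^Q$ of finite order.

By (3), each component $b$ of $B$ is homologous, in its complementary region, to a generator of the homology. We orient the corresponding component $b^Q$ of $L^Q$ accordingly. Then $\psi$ acts on the oriented circles $b^Q$ as $\varphi$ acts on the oriented circles $b$. So it suffices to prove that $\psi=1$.

The knots $K^Q$, $M^Q$ and $M'^Q$ have pairwise linking numbers zero, and they have $\mu=\pm1$. Indeed, take Seifert surfaces for them, each missing the other two knots. Extend these across the complementary regions, using homologies to $K,M,M'$ in their three regions and parallel surfaces in place of meridian discs elsewhere. This produces Seifert surfaces for $K,M,M'$ with the same triple points.

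If $\psi\ne1$, some power $\rho$ of $\psi$ has prime order $p$, and it preserves the three oriented knots. If $\rho$ acts freely, two invariant knots project to generators of the first homology of a lens space. Their linking number is then prime to $p$, a contradiction. So $\rho$ is a rotation. An invariant oriented knot other than the axis misses the axis and links it a number of times prime to $p$. Hence none of our three knots is the axis. Their images in $S^3/\rho\cong S^3$ have pairwise linking numbers zero. Lifting Seifert surfaces of these images, we find $\mu\equiv0\pmod p$. This contradicts $\mu=\pm1$.
\end{proof}

\begin{Corollary}\label{cor:linear}
All groups of kinds {\rm(a)} and {\rm(d)} are realised.
\end{Corollary}

\begin{proof}
It remains to treat a pattern $\Lambda$ that is not in setting (P). The only possible axial component is $A$, because the other axes of elements of $\Or(2)\times\Or(2)$ meet $R$. Every other component lies in a mirror containing $R$, and hence in a meridian disc of $W$.

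If $\Lambda=A$, the group is some $\Pi_1^U$. It is realised by tying into $A$ a knot with symmetry group $U$.

Otherwise, we may move the components other than $A$ off $A$ equivariantly. Indeed, a circle through the centre of a meridian disc is not invariant under a non-trivial rotation of that disc, and a single reflection does not prevent the move. Now interchange $z$ and $w$. This turns $\Lambda\setminus A$ into a pattern in setting (P), to which we add the new core if $A$ belonged to $\Lambda$. The only effect on the pattern group is to multiply $\kappa$, and the sign of the core, by $\chi$. We undo this by grafting with $\Psi$, using Lemmas~\ref{lem:buffer} and~\ref{lem:graft}.
\end{proof}

\section{Structure of the symmetry group of a link}\label{s:structure}

Call a subgroup of $\Gamma(X)$ \emph{constructible} if it is obtained as in Theorem~\ref{thm:main}(1). Call a pattern group \emph{constructible} if it is obtained from groups (c) and (d) by successive graftings.

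\begin{Theorem}\label{thm:structure}
If $L$ is non-split, then $\Sigma(L)$ is constructible.
\end{Theorem}

Every subgroup of $\Gamma_1$ is of kind (a), as one sees from the action of $\V$ on $A$. The group of the Hopf link is of kind (b). So we assume that $L$ has at least two components and is not the Hopf link.

The pieces of $L$ and the tubular neighbourhoods of its components are the vertices of a tree. Consider the subtree spanned by the tubular neighbourhoods. Its \emph{centre} is a piece or a torus, and it is preserved by all symmetries up to isotopy. Each torus of the subtree has a side $Y$ facing away from the centre, and we call this side a \emph{branch}. A central torus bounds two branches.

A branch $Y$ has $H_1(Y)=\Z$. Its boundary carries two distinguished slopes, each null-homologous on one side. We consider only diffeomorphisms between branches that respect these slopes. Those of $(Y,L\cap Y)$ induce a pattern group $\Theta(Y)$, where $\kappa$ is the action on $H_1(Y)$.

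Let $Q$ be the central piece, or the piece of a branch $Y$ adjacent to $\partial Y$. Write
\[
L^Q=R\cup\Lambda\cup\OO.
\]
Here $\Lambda$ corresponds to the branches $Y_i$ adjacent to $Q$ and further from the centre. The knot $R$ corresponds to $\partial Y$, and is absent if $Q$ is central. The link $\OO$ corresponds to the remaining regions, which are exteriors of non-trivial knots, so $\OO$ is trivial by (T2).

Consider the symmetries of $L^Q$ that preserve $\Lambda$ and $R$, and whose restrictions to $Q$ extend over these knot exteriors. Let $\Sigma_Q$ be the group they induce on $\Lambda$. When $R$ is present, we regard $\Sigma_Q$ as a pattern group with $\kappa=\chi\epsilon_R$.

\begin{Lemma}\label{lem:decomp}
The group $\Sigma(L)$, respectively $\Theta(Y)$, is a graft of the groups $\Theta(Y_i)$ into $\Sigma_Q$. If the centre is a torus, $\Sigma(L)$ is a graft of the groups of its two branches into the group of the Hopf link.
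\end{Lemma}

\begin{proof}
Let $a(i)$ be the diffeomorphism class of $(Y_i,L\cap Y_i)$. Identify each such pair with a fixed representative of its class, and let $v_i$ be the signs of the identification. A diffeomorphism between boundary tori that respects the distinguished slopes is determined up to isotopy by its signs. So diffeomorphisms of $Q$ and of the $Y_i$ can be glued exactly when \eqref{eq:match} holds. Every symmetry arises in this way by (T1). For a central torus, replacing both sides as in (T2) gives the Hopf link, and the same argument applies.
\end{proof}

The group of a tubular neighbourhood is $\Pi_1$. By induction over the tree, Theorem~\ref{thm:structure} therefore follows from the next three claims.

\begin{Claim}
If $Q$ is Seifert fibred, then $\Sigma_Q$ is constructible.
\end{Claim}

\begin{proof}
A symmetry of $L^Q$ acts on the fibre by a sign $\delta$. Orient the components by the fibre where possible. Then $\epsilon=\delta$ on every component, except on one whose meridian is the fibre, where $\epsilon=\chi\delta$.

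Let $U<\V$ be the group of pairs $(\chi,\delta)$ occurring in the definition of $\Sigma_Q$. By (T3), $\Sigma_Q$ is the product of $U$ and the symmetric group on the ordinary components of $\Lambda$. It is obtained from $\Pi_m$, where $m$ is the number of components of $\Lambda$, by grafting $\Pi_1^U$ at every component. We use separate indices for the non-ordinary components, and correct signs with $\Psi$ where necessary. If $Q$ is central, we graft the result into $\Gamma_1$.
\end{proof}

When $Q$ is hyperbolic, $\Sigma_Q$ is induced by a finite group $G<\Or(4)$ preserving $R$, $\Lambda$ and $\OO$.

\begin{Claim}
If $Q$ is hyperbolic and central, then $\Sigma_Q$ is of kind {\rm(a)} or {\rm(b)}.
\end{Claim}

\begin{proof}
We may suppose that every component of $\Lambda$ is axial. It suffices to show that $\OO=\emptyset$, for then $\Lambda$ consists of great circles and $\Sigma_Q=\Sigma(\Lambda)$. The argument extends one in \cite[Lemma 4.3]{PS}.

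If $\OO\ne\emptyset$, take a disc $D$ as in (T5) in the exterior of $\OO$. Suppose that $D$ meets a component $K$ of $\Lambda$. A rotation with axis $K$ then preserves $D$. It fixes no point of $\partial D$, so it acts on $D$ as a rotation about the point $K\cap D$. The finite stabiliser of $D$ has a common fixed point in $D$. Hence $D$ meets $\Lambda$ at most once. So $D\cap Q$ is a compressing disc, or an annulus joining two different boundary tori. Both are impossible in a hyperbolic piece.
\end{proof}

\begin{Claim}
If $Q$ is hyperbolic and not central, then $\Sigma_Q$ is constructible.
\end{Claim}

\begin{proof}
The knot $R$ need not be a great circle, and we replace it by one.

\medskip
{\bf Case 1.} \emph{$R$ is axial or planar.} An axial $R$ is a great circle. A planar $R$ lies in a $G$-invariant mirror. By the classification of finite group actions on the $2$-sphere, an equivariant isotopy of this mirror carries $R$ to a great circle, and the isotopy extends to $S^3$. In both cases $\Sigma_Q$ is of kind (d).

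\medskip
In the remaining cases $G$ acts faithfully on $R$. Then $G_0=\ker\epsilon_R$ is cyclic and acts freely on $R$. Every element outside $G_0$ is an involution that inverts $G_0$ and has two fixed points on $R$.

\medskip
{\bf Case 2.} \emph{$G_0$ contains a non-trivial rotation of odd order.} Its axis $R'$ is $G$-invariant. Each component of $R\cup\Lambda$ is equal to $R'$ or disjoint from it. Since $R$ links $R'$ non-trivially, $\epsilon_{R'}=\kappa$.

If $R'\not\subset\Lambda$, then $\Sigma_Q$ is obtained by grafting into $\Psi$ the group (d) of the pattern $\Lambda$ with root $R'$. If $R'=\Lambda$, then $\Sigma_Q$ is some $\Pi_1^U$. Otherwise, start from $\Pi_2$ and give its components different indices. Let the first represent $R'$. At the second, graft $\Psi$ and then the group of the pattern $\Lambda\setminus R'$ with root $R'$.

\medskip
{\bf Case 3.} \emph{$G_0$ contains no such rotation.} We first find an invariant great circle $R'$ on which $G$ acts faithfully with $\epsilon_{R'}=\epsilon_R$.

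Suppose that $|G_0|\ge3$. There is a $G$-invariant plane on which $G_0$ acts as a rotation group of order at least $3$. The kernels of $G_0$ on this plane and on its orthogonal complement have coprime orders, and neither contains a non-trivial element of odd order. So one kernel is trivial, and we take the unit circle of the corresponding plane.

Suppose that $|G_0|\le2$. If $G=\{1,\iota,\tau,\tau\iota\}$ with $\iota\in G_0$, choose points $x,x'\in R$ fixed by $\tau$ and $\tau\iota$ respectively, and take the plane spanned by $x-\iota x$ and $x'-\iota x'$. If $G=G_0=\{1,\iota\}$, then $\iota$ is not a reflection, and we take a plane in its $(-1)$-eigenspace. If $G=\{1,\tau\}$ reverses $R$, take a plane meeting both eigenspaces. If $G=1$, take any plane.

A point of $R'$ with non-trivial stabiliser has stabiliser $\{1,\tau\}$ for some $\tau\notin G_0$. The fixed set of $\tau$ meets $R$. So it is a pair of points of $R$, a circle that meets $\Lambda$ in a finite set, or a $2$-sphere. In each case, equivariant general position makes $\Lambda$ disjoint from $R'$. Thus $\Sigma_Q$ is the group (d) of the pattern $\Lambda$ with root $R'$.
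\end{proof}

\section{Proofs of Theorems~\ref{thm:main}, \ref{thm:example} and~\ref{thm:brunnian}}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) follows from Lemma~\ref{lem:graft}, Corollary~\ref{cor:linear} and Theorem~\ref{thm:structure}.

A link splits uniquely into non-split summands, and a symmetry permutes them. Conversely, diffeomorphisms between the summands that have the same ambient sign can be assembled into a symmetry. Hence $\Sigma(L)$ is the split sum of the groups of the summands. Here $a(i)$ is the type of the $i$th summand up to mirror image, and $\eta_i$ records whether it is the chosen representative or its mirror image.

To realise a given split sum, realise each $\Sigma_a$. Make the resulting links pairwise inequivalent, even up to mirror image, by inserting buffers with new labels. Then take the prescribed split union. This proves (2).
\end{proof}

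\begin{proof}[Proof of Theorem~\ref{thm:example}]
The first group is of kind (a): take the orbit of a small circle under $(\Z/p)^2<\SO(2)\times\SO(2)$.

Suppose that $\Sigma(L)$ is the second group. Then a symmetry preserving one component preserves all of them. If $L$ were split, it would have at least three summands, and two of them could be interchanged while a third stayed fixed. So $L$ is non-split. The branches at the centre are permuted transitively, so their number is odd, and the centre is a piece $Q$.

Suppose that such a branch contains more than one component. Some symmetry preserves the branch and permutes its components with order $p$. Its square has trivial signs on the boundary torus, so its restriction to the branch extends by the identity, which is impossible. Thus each branch contains one component. Similarly, the square of a suitable symmetry identifies any two branches with trivial signs. If $Q$ were Seifert fibred, (T3) would then give a transposition. So $Q$ is hyperbolic.

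The symmetries of $L$ induce a finite group $G<\Or(4)$ that maps onto $\{\pm1\}\times(\Z/p)^2$. A Sylow $p$-subgroup $P$ of $G$ lies in a maximal torus of $\SO(4)$. It has rank two, and $P/P^p$ is identified with $(\Z/p)^2$. By the Frattini argument, $P$ is normalised by an orientation-reversing element $\nu$, which we may take of $2$-power order. As $\nu$ acts trivially on $P/P^p$, it centralises $P$. But $P$ contains all elements of order $p$ in the torus, so its centraliser in $\Or(4)$ is the torus itself. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:brunnian}]
Suppose that $\Sigma(L)$ maps onto $\{\pm1\}\times S_n$. A Brunnian link is non-split. The partition of its components into branches at the centre is $S_n$-invariant. So the centre is a piece $Q$, and each adjacent branch $Y_i$ contains one component. Write $L^Q=\Lambda\cup\OO$ as before. The $Y_i$ are diffeomorphic to one another. They are solid tori, since otherwise $L^Q$ would be trivial by (T2).

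\begin{Claim}\label{c:trivial}
Deleting any component of $\Lambda$ from $L^Q$ leaves a trivial link.
\end{Claim}

Otherwise the remaining link has a non-split summand other than the unknot. The boundary tori of this summand stay incompressible when the branches and knot exteriors are glued back. Then the group of a proper sublink of $L$ contains $\Z^2$. This is impossible, since that group is free.

If $Q$ were Seifert fibred, all components of $\Lambda$ would be ordinary. They would link one another, or they would all link the ring of a key-chain, which would belong to $\OO$. Both possibilities contradict Claim~\ref{c:trivial}. Hence $Q$ is hyperbolic, and we obtain a finite group $G<\Or(4)$, preserving $\Lambda$ and $\OO$, which maps onto $\{\pm1\}\times S_n$.

Let $H$ be the stabiliser of a component of $\Lambda$. The subgroup $H_0<H$ of elements with trivial signs acts by translations on a torus around this component. So $H_0$ is abelian, and $H/H_0$ embeds in $\V$. Thus $H$ is metabelian. It maps onto $S_{n-1}$, so $n=4$.

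Let $N$ be the kernel of $G\to S_4$, and choose an orientation-reversing $\nu\in N$. Let $G^+=G\cap\SO(4)$, and let $\bar G$ be its image in $\SO(4)/\pm1=\SO(3)\times\SO(3)$. The group $\bar G$ still maps onto $S_4$. Conjugation by $\nu$ exchanges the two factors, so the two projections of $\bar G$ are isomorphic. They are not cyclic, dihedral or tetrahedral, since $\bar G$ is not metabelian. They are not icosahedral, since $\bar G$ is not perfect. So they are octahedral.

Suppose that $\bar G$ meets a factor non-trivially. Then it contains the product $D$ of the two normal Klein four-groups. The image of $D$ in $S_4$ has order at most $4$, so the kernel $D_0$ of $D\to S_4$ is non-trivial. A Sylow $3$-subgroup of $H$ lies in $H_0$, so it is normal in $H$. Its image therefore centralises the normal $2$-subgroup $D_0$. But it is also a Sylow $3$-subgroup of $G$, so it projects non-trivially to both factors and fixes no non-trivial element of $D$. This is a contradiction.

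Hence $\bar G$ is conjugate to the diagonal octahedral group. We may assume that $G^+$ acts on $\R^3\oplus\R$ by rotations of a cube, up to sign, and that $N\cap G^+\subset\{\pm1\}$. The commutator subgroup of $G^+$ is then the tetrahedral group $T<\SO(3)$, which acts on the four components as $A_4$. The map $g\mapsto[\nu,g]$ is a homomorphism $G^+\to\{\pm1\}$, so $\nu$ centralises $T$. Thus $\nu=\pm r$, where $r$ is the reflection in $\R^3$.

\medskip
{\bf Case 1.} $\nu=-r$. The product of $\nu$ and a half-turn in $T$ is a reflection that preserves no component of $\Lambda$. So its mirror misses $\Lambda$. But $\nu$ exchanges the two sides of this mirror and preserves every component, a contradiction.

\medskip
{\bf Case 2.} $\nu=r$. Suppose that a component of $\Lambda$ meets the mirror of $r$ in just two points. These points are fixed by the element of order $3$ in $T$ that preserves the component, so the component is its axis. Then it passes through the two points fixed by $T$, and so do the other three components. This is absurd, so $\Lambda$ lies in the mirror.

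By Claim~\ref{c:trivial}, each component of $\Lambda$ is null-homotopic in $S^3\setminus\OO$. Folding along the mirror shows that it is null-homotopic in a closed hemisphere with $\OO$ removed. By Dehn's lemma it bounds a disc whose interior misses the mirror and $\OO$. This disc compresses $\partial Q$, a contradiction.
\end{proof}

\section{The auxiliary circles}\label{s:circles}

We now prove Lemma~\ref{lem:cut}. The mirrors cut $S^3$ into \emph{chambers}; if there are no mirrors, $S^3$ is the only chamber. The \emph{faces} are the components of the set of points lying on exactly one mirror. In setting (P), a mirror that contains $R$ is also cut along $R$. Faces meet along \emph{edges}. All circles below are added in whole $G$-orbits.

\subsection{The link $\OO^0$}\

\medskip
{\bf Case 1.} \emph{$\Lambda$ has a regular component.} Put a station on it, so that every chamber contains a station. For every face $F$ and every component of $F\setminus(\Lambda\cup R)$, add at least two small circles crossing that component perpendicularly.

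\medskip
{\bf Case 2.} \emph{$\Lambda$ has no regular component.} Call a face \emph{active} if it contains an arc of $\Lambda$, and put a station in every active face. Let $X$ be the union of the closed active faces, and call the components of $S^3\setminus X$ \emph{cells}. Consider the edges in $X$ that are not contained in $R$. Cut them at the vertices and at the points where $\Lambda\cup R$ crosses them, and call the resulting parts \emph{segments}. Encircle each segment by at least two small circles, lying in planes perpendicular to it.

\medskip
In both cases, let $\OO^0$ consist of all these circles, including those of the stations. Adding stations if necessary, we obtain property (1). The circles lie in disjoint balls that miss $R$, with one station or one circle in each ball. So $R\cup\OO^0$ is trivial. In particular, meridians of two different components of $\OO^0$ never commute in
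\[
\pi=\pi_1(E),\qquad E=S^3\setminus B.
\]

\begin{Claim}\label{c:cells}
In Case 2, the path completion of each cell $\Omega$ is a $3$-ball, and $B\cap\Omega$ is a trivial tangle in it. The part of its boundary that lies in $R$ is a finite set or a single arc.
\end{Claim}

\begin{proof}
The circles of $\OO^0$ contribute small trivial tangles near the boundary. So we need only show that $\Lambda\cup R$ contributes at most one unknotted arc.

In setting (U), $\Omega$ is filled by the translates of a chamber under the group generated by the reflections in its inactive faces. This is a proper parabolic subgroup of the reflection group, so $\Omega$ is convex and lies in a hemisphere. Planar components lie in $X$. If an axial component meets $\Omega$, the rotation about it preserves $\Omega$, so the component passes through the centre of mass of $\Omega$. Hence there is at most one such component, and it meets $\Omega$ in a geodesic arc.

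In setting (P), $X$ is a union of pages $\{\arg w=\mathrm{const}\}$ and $\{\arg z=\mathrm{const}\}$. Indeed, the faces in a given page are permuted transitively by the reflections of the other family. There are pages of the first kind by hypothesis, and $\Lambda\subset X$. If there are no pages of the second kind, $\Omega$ is a lune that $R$ crosses in one geodesic arc. Otherwise $\Omega$ is the join of an arc of $A$ and an arc of $R$.
\end{proof}

\subsection{The link $\OO$}
In Case 1, let $Z$ be the set of points of a chamber that have trivial stabiliser, and put $Z^\circ=Z\setminus B$. In Case 2, let $Z$ be the set of points of an active face whose stabiliser has order two, and put $Z^\circ=Z\setminus(R\cup\OO^0)$. In both cases $Z^\circ$ is connected, and it covers its quotient $\bar Z^\circ$ by the stabiliser of $Z$.

Consider arcs $\alpha\subset Z$ that project injectively to the quotient, miss $R\cup\OO^0$, and cross $\Lambda$ finitely many times. The \emph{strip} of $\alpha$ is a thin rectangle along $\alpha$ which meets $B$ only at these crossings, transversely. In Case 2 we take it perpendicular to the mirror and symmetric. Its translates under $G$ are equal or disjoint.

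In a station, $M$ bounds a disc $D$ that misses $M'$ and meets $K$ twice. Let $\tau\subset D\cap Z$ be an arc through both intersection points, with its strip contained in $D$. The punctured disc $D\setminus K$ is incompressible in the complement of $K\cup M\cup M'$, because $\mu\ne0$ prevents $M$ from splitting off. Hence the punctured strip of $\tau$ carries a non-abelian subgroup of $\pi$.

For one $Z$ in each $G$-orbit, choose finitely many arcs as follows.
\begin{itemize}
\item[(i)] Arcs that begin with $\tau$, end with a parallel copy of a translate of $\tau$, and represent a set of generators of $\pi_1(\bar Z^\circ)$.
\item[(ii)] In Case 2, arcs beginning with $\tau$ whose translates cross every component of $\Lambda\cap Z$.
\end{itemize}
In Case 1 the arcs (i) exist by general position. In Case 2 they exist because the fundamental group of a surface is generated by simple loops, and because the arcs are allowed to cross $\Lambda$.

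For each chosen arc and each run of consecutive crossings on it, take the boundary of the part of the strip containing just those crossings. Add these circles one orbit at a time. At each step, perturb the arc and make the strip thinner, so that the strip misses all circles added earlier. Let $\OO$ be the union of $\OO^0$ and the new circles. Each new orbit bounds disjoint discs that miss $R$ and the earlier circles. Hence $R\cup\OO$ is trivial.

\subsection{Spheres and tori}
Let $S$ be a sphere or a torus in $S^3\setminus(B\cup\OO)$. By van Kampen's theorem, $\pi$ is the amalgamated product of the images of the groups of the two sides of $S$, over the image of $\pi_1(S)$. So $\pi$ acts on a tree with abelian edge stabilisers. Every meridian of $B$, and every circle of $\OO\setminus\OO^0$, fixes a vertex.

Call a connected subset of $E$ \emph{anchored} if the image of its fundamental group in $\pi$ is non-abelian and fixes a vertex. That vertex is unique, because edge stabilisers are abelian. Thus each \emph{lift} of an anchored set, meaning each component of its preimage in the universal cover of $E$, determines a vertex. We shall repeatedly use the following consequence:
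\begin{itemize}
\item[$(*)$] two lifts of anchored sets determine the same vertex if their stabilisers have non-abelian intersection.
\end{itemize}

\begin{Claim}\label{c:strips}
The punctured strips of the chosen arcs, and their translates, are anchored.
\end{Claim}

\begin{proof}
Let $x_1,\dots,x_k$ be the meridians at the successive crossings, based along one side of the strip. Every product $x_i\cdots x_j$ is represented by a circle of $\OO\setminus\OO^0$ or is a meridian, so it fixes a vertex. Apply (T6) to the generators $g_j=x_1\cdots x_j$. The group is non-abelian because the arc contains a copy of $\tau$.
\end{proof}

\begin{Claim}\label{c:regions}
In Case 1, each chamber with $B$ removed is anchored. In Case 2, a thin neighbourhood of each active face, with $B$ removed, is anchored.
\end{Claim}

\begin{proof}
Let $Z^+$ be $Z^\circ$ in Case 1, and a nearby parallel copy of $Z^\circ$ in Case 2. Fix a lift of $Z^+$, and consider the lifts of the punctured strips of $\tau$ and its translates that meet it. By (i), any two of them are connected by a chain of lifts of the strips in Claim~\ref{c:strips}. By $(*)$ they all determine the same vertex. The stabiliser of the lift of $Z^+$ permutes them, so it fixes that vertex.

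In Case 1 this suffices, since the singular set in a chamber has codimension at least two. In Case 2, the group of the neighbourhood is generated by $\pi_1(Z^+)$ and one meridian for each component of $\Lambda\cap Z$. These meridians fix the same vertex, by (ii) and Claim~\ref{c:strips}.
\end{proof}

\begin{Claim}\label{c:global}
The group $\pi$ fixes a vertex.
\end{Claim}

\begin{proof}
In Case 1, consider lifts of two chambers that are adjacent along a lift of a component of $F\setminus B$, for some face $F$. That component is punctured by two circles of $\OO^0$, so its group is non-abelian. By $(*)$, the two lifts determine the same vertex. The chambers and faces fill $E$ up to a subset of codimension two. So all lifts of chambers determine the same vertex, and $\pi$ fixes it.

In Case 2, we first show that $\Omega\setminus B$ is anchored for each cell $\Omega$. Take a sphere in $\Omega$ very close to the boundary. By Claim~\ref{c:cells}, its intersection with $E$ carries $\pi_1(\Omega\setminus B)$. This remains true if we delete from the sphere the ends of the segments and the arc corresponding to $R$, if there is one.

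What remains is a connected union of punctured copies of active faces, joined along copies of segments. Each copy of a face is punctured by the two circles of a station, so it is anchored by Claim~\ref{c:regions}. Two circles encircling a segment puncture both adjacent faces, and their meridians generate a non-abelian group carried by both. By $(*)$, lifts of faces that are adjacent along a lift of a segment determine the same vertex. Hence $\Omega\setminus B$ is anchored.

Finally, the cells and the neighbourhoods of the active faces fill $E$ up to a subset of codimension two. They overlap in thickened copies of active faces, whose groups are non-abelian. Applying $(*)$ once more proves the claim.
\end{proof}

By Claim~\ref{c:global}, the amalgamated product is trivial. So $S$ has a side $Y$ such that $\pi_1(Y\setminus B)$ and $\pi_1(S)$ have the same image in $\pi$. Let $k$ be the number of components of $B$ in $Y$. Linking numbers with these components define a surjection $\pi_1(Y\setminus B)\to\Z^k$, and hence a surjection $\pi_1(S)\to\Z^k$. The latter factors through the first homology of the other side of $S$.

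If $S$ is a sphere, this homology group vanishes, so $k=0$. Thus $B$ lies in a single non-split summand of $B\cup\OO$, and we discard the other summands. The discarded circles are null-homotopic in $E$, so the argument above remains valid for the smaller link. This proves (2).

If $S$ is a torus, the homology group is $\Z$, so $k\le1$. When $k=1$, the component of $B$ in $Y$ has linking number $\pm1$ with a generator of this group, so it generates $H_1(Y)$. This proves (3), and completes the proof of Lemma~\ref{lem:cut}. \qed

\end{document}
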